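\documentclass[amssymb,nobibnotes,aps]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Nonradial Stability of Stars in Scalar-Tensor Theory of Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a static spherical star in scalar-tensor gravity has no growing nonradial mode, polar or axial, if it is radially stable and satisfies the Schwarzschild criterion. The perturbations of the fluid, the spacetime and the scalar field are all retained. The coupling function, the scalar potential and the compactness are arbitrary. The proof writes the conserved energy of each multipole as a sum of nonnegative terms. In general relativity the radial hypothesis is not needed, and we obtain a relativistic version of the Antonov--Lebovitz theorem.
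\end{abstract}

\maketitle

\section{Introduction}
\label{sec:I}

In scalar-tensor theories matter couples to the metric $A^2(\varphi)g_{*\mu\nu}$, built from a tensor field and a scalar field \cite{Damour1992}. Neutron stars are a sensitive test of these theories. For $A=e^{\beta\varphi^2/2}$ with $\beta$ sufficiently negative they undergo spontaneous scalarization, and their structure departs strongly from that predicted by general relativity \cite{Damour1993,Harada1998}.

Sotani and Kokkotas \cite{SK} derived the equations for the nonradial oscillations of such stars. They computed the axial $w$ modes for two equations of state and left open the polar spectrum, where the fluid, the spacetime and the scalar field oscillate together. Later numerical work has covered axial modes for many equations of state \cite{Motahar}, radial modes \cite{Mendes}, and polar modes \cite{Kruger,Blazquez}. These calculations follow selected modes of selected models, so they cannot exclude a growing mode elsewhere in the spectrum. On the analytic side, Kase et al.\ \cite{Kase} obtained the conditions for the absence of ghosts and of gradient instabilities. Those conditions are local and do not control modes whose wavelength is comparable to the star.

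In Newtonian gravity the question is settled by the theorem of Antonov and Lebovitz: a star that satisfies the Schwarzschild criterion against convection is stable to all nonradial perturbations \cite{Antonov,Lebovitz,LWZ}. For general relativity, Detweiler and Ipser \cite{DI} gave a variational principle for $l\ge2$. They also excluded zero-frequency modes when the density decreases outwards and the Schwarzschild discriminant does not vanish. The review \cite{KR} nevertheless lists a rigorous proof of stability as missing. The work closest to ours is that of Prabhu, Schiffrin and Wald \cite{PSW}. They split Friedman's canonical energy \cite{Friedman} into a kinetic and a potential part and proved that the former is positive, which leaves the sign of the latter to be determined. The recent stability theorems for relativistic stars \cite{HL,HX} concern spherical perturbations. To our knowledge the polar problem has remained open even without a scalar field.

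Here we determine the sign of the potential energy. We show that a radially stable star which satisfies the Schwarzschild criterion has no growing mode with $l\ge1$, for any coupling function and scalar potential. There are two main steps. First, the Hamiltonian constraint makes the potential energy independent of the lapse perturbation, and a suitable lapse turns it into a sum of squares plus one form $B$ which does not depend on $l$. Second, a translation of the star is a zero mode of $B$, and radial stability forces it to be the lowest mode. The use of the translation mode is borrowed from the Newtonian theory (see, e.g., \cite{LZ}).

Section \ref{sec:II} describes the stellar models, and Section \ref{sec:III} the perturbations and their energy. In Section \ref{sec:IV} we prove that the energy is nonnegative and deduce the theorem, which is discussed in Section \ref{sec:V}. Three Appendices contain the conservation law, the second variation of the static action, and some elementary estimates. We use units with $c=G_*=1$ and signature $(-,+,+,+)$.

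\section{Equilibrium stars in scalar-tensor gravity}
\label{sec:II}

We work in the Einstein frame, with the action
\begin{equation}
\mathcal S=\frac1{16\pi}\int\sqrt{-g_*}\left[R_*-2g_*^{\mu\nu}\varphi_{,\mu}\varphi_{,\nu}-4V(\varphi)\right]d^4x+\mathcal S_m[\Psi_m,A^2(\varphi)g_{*\mu\nu}].
\label{action}
\end{equation}
The functions $A>0$ and $V$ are smooth, and $\alpha=d\ln A/d\varphi$. Reference \cite{SK} treats $V=0$ and $A=e^{\beta\varphi^2/2}$. By general relativity we mean $A=1$ and $V=0$, with the scalar field omitted. The equilibrium metric is
\begin{equation}
ds_*^2=-N^2dt^2+\gamma_{ij}dx^idx^j=-e^{2\Phi}dt^2+e^{2\Lambda}dr^2+r^2d\Omega^2 .
\end{equation}
The covariant derivative and volume element of $\gamma$ are $D_i$ and $d\Sigma$.

The matter is a perfect fluid filling the ball $r<R$, with physical energy density $\tilde\rho$ and pressure $\tilde P$. We put
\begin{equation}
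\rho=A^4\tilde\rho,\qquad p=A^4\tilde P,\qquad \sigma=N(\rho+p).
\end{equation}
We assume the following.
\begin{enumerate}
\item In equilibrium $\tilde P=\tilde P(\tilde\rho)$. This function is smooth for $\tilde\rho>0$, with $c_e^2=d\tilde P/d\tilde\rho>0$. The adiabatic sound speed $c_s$ is smooth inside the star and may differ from $c_e$. Both speeds are bounded.
\item $\tilde\rho$ and $\tilde P$ are positive inside the star and tend to zero at its surface, and $\sigma/c_e^2$ is integrable. This holds for a polytropic outer layer of any positive index with nonzero surface gravity.
\item The solution has a regular center and no horizon. At infinity $\Phi$, $\Lambda$ and $\varphi-\varphi_0$ are $O(1/r)$, and each derivative gains a factor $1/r$.
\end{enumerate}
Neither the density nor the scalar field need be monotonic. The Schwarzschild criterion \cite{Thorne} is
\begin{equation}
\kappa\equiv c_s^2-c_e^2\ge0 .
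\label{schw}
\end{equation}

Let $\eta=\int_0^{\tilde P}d\tilde P/(\tilde\rho+\tilde P)$. Hydrostatic equilibrium says that $\eta+\Phi+\ln A$ is constant in the star. Keeping this constant fixed, we can regard $p$ and $\rho$ as functions of $(\Phi,\varphi)$ for $r<R$. We set them to zero for $r>R$. They satisfy
\begin{equation}
\partial_\Phi p=-(\rho+p),\qquad \partial_\varphi p=\alpha(3p-\rho),\qquad \partial_\Phi\rho=-(\rho+p)/c_e^2 .
\label{thermo}
\end{equation}
The static field equations are then the Euler--Lagrange equations of
\begin{equation}
I[N,\gamma,\varphi]=\int N\left[-\tfrac12R[\gamma]+|D\varphi|^2+2V-8\pi p(\Phi,\varphi)\right]d\Sigma .
\label{I}
\end{equation}
As is customary for static fields, we introduce the conformal metric $\hat\gamma=N^2\gamma$. We also write $\psi=(\Phi,\varphi)$. Up to a surface term,
\begin{equation}
I=\int\left[-\tfrac12R[\hat\gamma]+|\hat D\psi|^2+W(\psi)\right]d\hat\Sigma,\qquad W=e^{-2\Phi}(2V-8\pi p).
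\label{Ihat}
\end{equation}
On the background $\hat\gamma=dx^2+s^2d\Omega^2$, where $dx=Ne^{\Lambda}dr$, $s=Nr$, and $x=0$ at the center. From now on \emph{a prime means $d/dx$}, and integrals over $x$ run from $0$ to $\infty$. With
\begin{equation}
k=s'/s,\qquad v=\psi'=(\Phi',\varphi'),
\end{equation}
the background equations are (see Appendix \ref{app:B})
\begin{equation}
v'+2kv=\tfrac12\nabla W,\qquad W=\frac1{s^2}+|v|^2-k^2,\qquad k'=-\frac1{s^2}-2|v|^2 .
\label{bg}
\end{equation}
Here $\nabla W$ is the gradient with respect to $\psi$. We denote the Hessian by $W_{\psi\psi}$.

Two consequences will be needed. Since $k'<0$ and $k\to0$ at infinity, $k$ is positive everywhere. Next, differentiating the first equation in (\ref{bg}) and using the third, we find
\begin{equation}
-(s^2v')'+2v+s^2Mv=0,\qquad M\equiv\tfrac12W_{\psi\psi}+4vv^{T}.
\label{zero}
\end{equation}
This expresses the freedom to translate the star.

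\section{Perturbation equations and conserved energy}
\label{sec:III}

We fix a real spherical harmonic $Y_{lm}$ of unit norm and put $\lambda=l(l+1)$. A scalar perturbation and its radial amplitude are denoted by the same letter. A mode has time dependence $e^{i\omega t}$, and it grows if ${\rm Im}\,\omega<0$. For such $\omega$ outgoing waves decay exponentially in $r$.

\subsection{Axial perturbations}
\label{sec:axial}

The axial sector is well understood, and we include it for completeness. For $l=1$ it contains only stationary rotations. For $l\ge2$ the wave equation \cite{SK,GS} can be written, with $dr_*=e^{\Lambda-\Phi}dr$, as
\begin{equation}
\partial_t^2X-\partial_{r_*}^2X+\left[(\lambda-2)\frac{N^2}{r^2}+r\,\partial_{r_*}^2\frac1r\right]X=0 .
\end{equation}
For a growing mode the standard integration by parts \cite{IK} gives
\begin{equation}
\omega^2\int|X|^2dr_*=\int\frac{|\partial_{r_*}(rX)|^2+(\lambda-2)N^2|X|^2}{r^2}\,dr_* .
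\end{equation}
Thus $\omega$ would be real, and no such mode exists.

\subsection{Polar perturbations}

We write $\delta N=N\nu$ and $\delta\varphi=\chi$, and we denote the shift by $S^i$ and the fluid displacement by $\zeta^i$. The spatial metric perturbation is taken in the Regge--Wheeler form
\begin{equation}
h_{ij}dx^idx^j=\left(\hat H_2e^{2\Lambda}dr^2+\hat Kr^2d\Omega^2\right)Y_{lm},
\end{equation}
which is available for every $l$. The time slicing is left free. In the notation of \cite{SK}, $\nu=-\hat H_0/2$.

We call a solution of the linearized equations \emph{admissible} if it meets the usual boundary conditions, in the following form. The fields $h_{ij},\nu,S^i,\chi$ are $C^1$ in space, are smooth away from the stellar surface, and have locally integrable second derivatives. They are $O(r^{-2})$ at infinity, each spatial derivative gaining a factor $1/r$. The displacement is smooth inside the star, and it and its divergence are bounded. The same holds for the time derivatives, locally uniformly in $t$.

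The extrinsic curvature, the scalar momentum, and the fluid velocity relative to the normal observers are
\begin{equation}
K_{ij}=-\frac{\partial_th_{ij}-2D_{(i}S_{j)}}{2N},\qquad
\Pi=\frac{\partial_t\chi-S^iD_i\varphi}{N},\qquad
w^i=\frac{\partial_t\zeta^i+S^i}{N}.
\label{mom}
\end{equation}
With $K=K^i{}_i$, they obey the momentum constraint
\begin{equation}
D^j(K_{ij}-K\gamma_{ij})=8\pi(\rho+p)w_i-2\Pi D_i\varphi .
\label{momc}
\end{equation}

The fractional change in the physical volume of a fluid element is
\begin{equation}
\Theta=A^{-3}D_i(A^3\zeta^i)+\tau,\qquad \tau=\tfrac12h^i{}_i+3\alpha\chi .
\label{Theta}
\end{equation}
The Lagrangian changes of density and pressure are $\Delta\tilde\rho=-(\tilde\rho+\tilde P)\Theta$ and $\Delta\tilde P=c_s^2\Delta\tilde\rho$. The Eulerian changes are therefore
\begin{equation}
\frac{\delta\tilde\rho}{\tilde\rho+\tilde P}=\frac H{c_e^2},\qquad
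\frac{\delta\tilde P}{\tilde\rho+\tilde P}=H-\kappa\Theta,\qquad
H\equiv-c_e^2\Theta-\zeta^iD_i\eta .
\label{H}
\end{equation}
We measure the departure from hydrostatic equilibrium by
\begin{equation}
G=H+\nu+\alpha\chi .
\end{equation}
On the background $D_i\ln(\sigma/A^3)=D_i\eta/c_e^2$. Using this in (\ref{H}), and in the Euler equation $N^{-1}\partial_tw_i+\delta[D_i\ln(NA)+D_i\tilde P/(\tilde\rho+\tilde P)]=0$, we obtain
\begin{gather}
H/c_e^2=-\sigma^{-1}D_i(\sigma\zeta^i)-\tau,\label{cont}\\
N^{-1}\partial_tw_i+D_iG-\frac{A^3}{\sigma}D_i\left(\frac{\sigma\kappa\Theta}{A^3}\right)=0 .\label{euler}
\end{gather}

Let $Q$ be the second-order term in the expansion of $I$ about the background. In Appendix \ref{app:A} we show that every admissible solution conserves the energy $\cE=\cK+\cU$, where
\begin{align}
\cK&=\int\left[\tfrac12N(K_{ij}K^{ij}-K^2)+N\Pi^2+4\pi\sigma|w|^2\right]d\Sigma,\label{K}\\
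\cU&=Q+4\pi\int\sigma\left(\frac{G^2}{c_e^2}+\kappa\Theta^2\right)d\Sigma .\label{U}
\end{align}
This is the scalar-tensor counterpart of the splitting used in \cite{PSW}.

To write down $Q$ we use the perturbations of $\hat\gamma$ and $\psi$,
\begin{equation}
a=\tfrac12\hat H_2+\nu,\qquad b=\tfrac12\hat K+\nu,\qquad u=(\nu,\chi),
\end{equation}
and the combination
\begin{equation}
J=b'+2v\cdot u-ka .
\label{J}
\end{equation}
The calculation in Appendix \ref{app:B} gives
\begin{equation}
Q=B[u]+\int\Big\{s^2\left[a^2|v|^2-2a(v\cdot u'-v'\cdot u)\right]-s^2J^2+(\lambda-2)\left(|u|^2-ab\right)\Big\}dx,
\label{Q}
\end{equation}
where
\begin{equation}
B[u]=\int\left(s^2|u'|^2+2|u|^2+s^2u\cdot Mu\right)dx .
\label{B}
\end{equation}
Both ingredients can be compared with known equations. Up to a factor, $J$ is the static part of the $r\theta$ Einstein equation in Appendix B of \cite{SK}. In general relativity $M=4\Phi'^2-4\pi N^{-2}[5\rho+9p+(\rho+p)/c_e^2]$, so $B$ is the quadratic form of the tidal equation \cite{Hinderer} continued to $l=1$.

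We shall evaluate $Q$ on functions which need not come from admissible solutions. Let $\cH$ be the space of functions on $(0,\infty)$ with $\int(s^2f'^2+f^2)dx<\infty$. Let $\cH_2$ consist of the pairs $(\nu,\chi)\in\cH\times\cH$ for which $\int s^2|V_{,\varphi\varphi}|\chi^2dx$ is also finite. Smooth functions of compact support in $(0,\infty)$ are dense in both spaces, and $Q$ is continuous for $a\in L^2$, $b\in\cH$, $u\in\cH_2$ (Appendix \ref{app:C}). Admissible perturbations lie in these spaces.

\section{Positivity of the energy}
\label{sec:IV}

\subsection{Kinetic energy}

The negative term in (\ref{K}) is removed by maximal slicing. The following lemma adapts the positivity result of \cite{PSW} to include a scalar field.

\begin{lemma}\label{lem:K}
For an admissible solution with $l\ge1$ there is a change of slicing, with new momenta $\bar K_{ij},\bar\Pi,\bar w^i$, such that
\begin{equation}
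\cK=\int\left[\tfrac12N\bar K_{ij}\bar K^{ij}+N\bar\Pi^2+4\pi\sigma|\bar w|^2\right]d\Sigma .
\label{Kpos}
\end{equation}
\end{lemma}

\begin{proof}
Since the background is static, a change of the time coordinate leaves $h_{ij}$, $\chi$ and $\zeta^i$ unchanged. It replaces $S_i$ by $\bar S_i=S_i+N^2D_iF$ for some function $F$. We have $\bar K=0$ if $D^i(N^2D_iF)=-NK$. The homogeneous radial solutions behave as $r^l$ and $r^{-l-1}$ at both ends, and by the maximum principle the regular one does not decay. Variation of parameters therefore gives a unique bounded solution, with $DF=O(r^{-1})$ and $DDF=O(r^{-2})$.

Consider the bilinear form associated with $\cK$. Suppose that one argument satisfies (\ref{momc}) and the other is produced by a shift alone. Then the form vanishes, by one integration by parts. The sum of the old and new momenta is of the first kind, their difference is of the second, and the surface term is $O(1/r)$. Hence $\cK$ has the same value in the two slicings.
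\end{proof}

\subsection{Potential energy}

Changing the lapse perturbation by $f$, with the spatial metric, the scalar field and the fluid held fixed, means
\begin{equation}
(a,b,\nu,\chi,G,\Theta)\ \longmapsto\ (a+f,\,b+f,\,\nu+f,\,\chi,\,G+f,\,\Theta).
\label{lapse}
\end{equation}
We use this only as a substitution in the functional $\cU$ at one instant. It is independent of the slicing chosen in Lemma \ref{lem:K}.

\begin{lemma}\label{lem:lapse}
The linearized Hamiltonian constraint holds if and only if $\cU$ is unchanged by (\ref{lapse}) for all $f\in\cH$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth with compact support. From (\ref{thermo}), $\partial_\Phi^2(e^\Phi p)=-N\rho+\sigma/c_e^2$. By (\ref{I}), the part of $Q$ quadratic in $f$ is thus
\[
\frac12\int f^2\left\{N\left(-\tfrac12R[\gamma]+|D\varphi|^2+2V+8\pi\rho\right)-\frac{8\pi\sigma}{c_e^2}\right\}d\Sigma .
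\]
The round bracket vanishes by the background Hamiltonian constraint. The remainder cancels the $f^2$ term coming from $G^2$ in (\ref{U}). The change of $\cU$ is therefore linear in $f$, with coefficient $\delta Q/\delta\nu+8\pi\sigma G/c_e^2$, where the derivative is taken at fixed $h_{ij}$ and $\chi$. The vanishing of this coefficient is the field equation obtained by varying the lapse in Eq.~(\ref{L}), that is, the Hamiltonian constraint.
\end{proof}

We next simplify $Q$ with the help of the translation mode. Let $B(\cdot,\cdot)$ be the bilinear form of $B$, and put $z(x)=\int_0^xa\,dx$. Then $zv\in\cH_2$ (Appendix \ref{app:C}). For smooth $y$ of compact support, Eq.~(\ref{zero}) gives
\begin{equation}
B(zv,y)=\int\left[s^2a\,v\cdot y'+z\,(s^2v'\cdot y)'\right]dx=\int s^2a\,(v\cdot y'-v'\cdot y)\,dx .
\label{Bzv}
\end{equation}
By continuity the first and last members agree for all $y\in\cH_2$. In particular,
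\begin{equation}
B[zv]=\int s^2a^2|v|^2dx .
\label{Bzz}
\end{equation}
Hence (\ref{Q}) becomes
\begin{equation}
Q=B[u-zv]-\int s^2J^2dx+(\lambda-2)\int\left(|u|^2-ab\right)dx .
\label{Q2}
\end{equation}
The term $-s^2J^2$ is negative and $-ab$ has no definite sign. A single choice of $f$ deals with both.

\begin{lemma}\label{lem:main}
Suppose that the Hamiltonian constraint holds, and let
\begin{equation}
f=\frac rN\int_x^\infty\frac Nr\,J\,dx .
\label{f}
\end{equation}
Denote by $\bar a,\bar b,\bar u,\bar G$ the result of the substitution (\ref{lapse}), and put $\bar z=\int_0^x\bar a\,dx$. Then
\begin{equation}
\cU=B[\bar u-\bar zv]+(l-1)(l+2)\int\left(\Big|\bar u-\frac{\bar b}{k}v\Big|^2+\frac{\bar b^2}{2s^2k^2}\right)dx
+4\pi\int\sigma\left(\frac{\bar G^2}{c_e^2}+\kappa\Theta^2\right)d\Sigma .
\label{main}
\end{equation}
\end{lemma}

\begin{proof}
We have $f\in\cH$ (Appendix \ref{app:C}), so by Lemma \ref{lem:lapse} we may evaluate $\cU$ on the barred quantities. Since $(\ln(r/N))'=k-2\Phi'$,
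\[
\bar J=J+f'+(2\Phi'-k)f=0 .
\]
This removes the second term of (\ref{Q2}). It also says that $\bar a=(\bar b'+2v\cdot\bar u)/k$. By (\ref{bg}), $(1/k)'=(s^{-2}+2|v|^2)/k^2$, and so
\begin{align*}
|\bar u|^2-\bar a\bar b&=|\bar u|^2-\frac{2\bar b\,v\cdot\bar u}{k}+\frac{\bar b^2}2\Big(\frac1k\Big)'-\Big(\frac{\bar b^2}{2k}\Big)'\\
&=\Big|\bar u-\frac{\bar b}kv\Big|^2+\frac{\bar b^2}{2s^2k^2}-\Big(\frac{\bar b^2}{2k}\Big)' .
\end{align*}
The last term integrates to zero, because $\bar b^2/k=O(x\bar b^2)$ vanishes at both ends (Appendix \ref{app:C}). Finally, $\lambda-2=(l-1)(l+2)$.
\end{proof}

For $l\ge1$ and $\kappa\ge0$, every term of (\ref{main}) after the first is nonnegative. It remains to find the sign of $B$.

\subsection{The role of radial stability}

We use the standard energy criterion for the equilibrium equation of state. We call the star \emph{radially stable} if $\cU\ge0$, with $\kappa$ set to zero, for all $l=0$ data that satisfy the Hamiltonian constraint and conserve the baryon number,
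\begin{equation}
\int\sigma\left(H/c_e^2+\tau\right)d\Sigma=0 .
\label{baryon}
\end{equation}
Here $a\in L^2$, $b\in\cH$, $u\in\cH_2$, and $H$ is bounded.

To recognize the familiar criterion, note that for $l=0$ one can set $\hat K=0$ without changing $\cU$ (Appendix \ref{app:B}). The constraint then expresses $\hat H_2$ through $\zeta^r$ and $\chi$. With zero shift, $\cK$ is a positive form in $\partial_t\zeta^r$ and $\partial_t\chi$. Thus $\cU$ is the numerator of the Rayleigh quotient for the squared radial frequencies, as in \cite{Chandra,SW}. Radial stability in this sense is also what the turning-point method tests \cite{Harada1998}.

\begin{lemma}\label{lem:B}
The form $B$ is nonnegative (a) for every star in general relativity, and (b) for every radially stable star in the theory (\ref{action}).
\end{lemma}

\begin{proof}
(a) Here $u=\nu$ and $v=\Phi'$. Since $(s^2\Phi')'=4\pi r^2(\rho+3p)$, we have $\Phi'>0$ for $x>0$. Every smooth $\nu$ of compact support can therefore be written as $z\Phi'$, and $B[\nu]\ge0$ by (\ref{Bzz}). The general case follows by density.

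(b) Suppose that $B[u_1]<0$ for some $u_1\in\cH_2$. We shall construct spherical data of negative energy. By (\ref{zero}), $B(v,y)=0$ for all $y\in\cH_2$. Hence $u_1$ and $v$ span a plane on which $B\le0$. On this plane the form
\[
B_0[u]=B[u]-2\int|u|^2dx
\]
is negative definite. By density, $B_0$ is also negative definite on some two-dimensional space $Z$ of smooth pairs with compact support in $(0,\infty)$.

For $u=(\nu,\chi)\in Z$, take $a=0$ and $H=-\nu-\alpha\chi$, so that $G=0$. We determine $b$ from the Hamiltonian constraint. By Lemma \ref{lem:lapse} this requires (\ref{Q}), with $\lambda=0$, to be stationary under (\ref{lapse}). Together with (\ref{J}) we obtain
\begin{align}
(s^2J)'+(k-2\Phi')s^2J+b&=s^2(v\cdot u'-v'\cdot u)+(s^2\nu')'-s^2(Mu)_1,\label{bode}\\
b'&=J-2v\cdot u,\nonumber
\end{align}
where the subscript $1$ denotes the $\Phi$ component. This is a linear system for $(b,s^2J)$ whose sources are integrable and have compact support. We take the solution which vanishes near $x=0$. It depends linearly on $u$.

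Beyond the support of $u$, the vector $(b,\,s^2J/x)$ obeys a homogeneous linear system in the variable $\ln x$. Since $s/x\to1$, $xk\to1$ and $x\Phi'\to0$, its matrix tends to
\[
\begin{pmatrix}0&1\\-1&-2\end{pmatrix},
\]
whose only eigenvalue is $-1$. Thus $b$ and $xb'$ are $O(x^{-1+\epsilon})$ for every $\epsilon>0$, and $b\in\cH$.

Equation (\ref{baryon}) is one linear condition on $Z$, so some $u\ne0$ in $Z$ satisfies it. For these data (\ref{U}) and (\ref{Q}) give
\[
\cU=B_0[u]-\int s^2J^2dx<0,
\]
which contradicts radial stability.
\end{proof}

\subsection{Results}

\begin{theorem}
Consider a star that satisfies the assumptions of Section \ref{sec:II} and the Schwarzschild criterion (\ref{schw}). Suppose that it is radially stable, or that the theory is general relativity. Then the following hold for every $l\ge1$.
\begin{enumerate}
\item[(i)] Every admissible polar solution satisfies $0\le\cK\le\cE$ and $0\le\cU\le\cE$ at all times, with $\cE$ constant. Each term of (\ref{Kpos}) and (\ref{main}) is nonnegative and bounded by $\cE$. In particular, for $l\ge2$,
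\begin{equation}
\int\frac{(\delta\varphi)^2}{1+2s^2\varphi'^2}\,dx\le\frac{\cE}{(l-1)(l+2)} .
\label{bound}
\end{equation}
\item[(ii)] Apart from pure gauge, there is no polar or axial mode with ${\rm Im}\,\omega<0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two assertions of (i) follow from Lemmas \ref{lem:K}, \ref{lem:main} and \ref{lem:B} and the conservation of $\cE$. The substitution (\ref{lapse}) does not change $\chi=\delta\varphi$, and the Cauchy--Schwarz inequality gives
\[
\chi^2\le(1+2s^2\varphi'^2)\left[\Big(\chi-\frac{\bar b\varphi'}k\Big)^2+\frac{\bar b^2}{2s^2k^2}\right].
\]
This proves (\ref{bound}).

Growing axial modes were excluded in Section \ref{sec:axial}. The real and imaginary parts of a growing polar mode are admissible solutions whose energy tends to zero as $t\to-\infty$. Their energy therefore vanishes identically, and (i) gives $\bar K_{ij}=\bar\Pi=\bar w^i=0$. By (\ref{mom}),
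\[
i\omega h_{ij}=2D_{(i}\bar S_{j)},\qquad i\omega\chi=\bar S^iD_i\varphi,\qquad i\omega\zeta^i=-\bar S^i .
\]
The spatial gauge transformation generated by $\bar S^i/(i\omega)$ removes $h_{ij}$, $\chi$, $\zeta^i$ and the shift. Only a bounded lapse perturbation $\nu$ can remain. The normal-normal component of the Ricci tensor is then $D^2N/N$, and its source is unperturbed. Hence $D^i(N^2D_i\nu)=0$. As in Lemma \ref{lem:K}, the only bounded solution with $l\ge1$ is $\nu=0$.
\end{proof}

Neither hypothesis can simply be dropped from the positivity statement. Suppose that $\kappa<0$ in a shell where $D_i\eta\ne0$. For any $l\ge1$ choose a polar displacement supported in the shell, with $\zeta^r\not\equiv0$ and $D_i(\sigma\zeta^i)=0$. Let all field perturbations and all momenta vanish. Then $G=0$, the constraints hold, and $\cE=4\pi\int\sigma\kappa\Theta^2d\Sigma<0$. This is the usual convective displacement.

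To see that a scalar field requires a further hypothesis, take $V=0$, $A=e^{\beta\varphi^2/2}$ and the background $\varphi=0$. The scalar perturbation decouples and obeys $\Box_*\chi=4\pi\beta(\rho-3p)\chi$ \cite{Harada1997}. If $\rho>3p$ somewhere, this equation has a growing mode of any given $l$ once $-\beta$ is large enough. The theorem shows, on scalarized backgrounds as well, that a nonradial instability of a convectively stable star cannot precede the radial one.

\section{Conclusion}
\label{sec:V}

We have shown that radial stability and the Schwarzschild criterion together exclude every growing nonradial mode of a star in scalar-tensor gravity. Under these conditions the whole nonradial spectrum of the oscillation problem posed in \cite{SK} lies in ${\rm Im}\,\omega\ge0$. This covers the fluid, spacetime and scalar families, with all their overtones. It holds for massless, massive and self-interacting fields and for either sign of $\beta$. A scalarized branch that passes the radial and convective tests therefore needs no separate search for unstable multipoles.

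In general relativity the Schwarzschild criterion alone suffices. The conclusion then includes ultracompact stars and stars beyond the maximum mass, whose growing modes must be spherical.

The result is linear, and it concerns nonrotating perfect fluids without density jumps. It gives no lower bound on damping rates, and it allows neutral perturbations such as translations of the star. In the presence of a scalar field it does not cover stars that owe their radial stability to $c_s>c_e$. The treatment of density jumps, which occur in self-bound stars and at first-order phase transitions, is a natural next step.

\appendix

\section{Conservation of the energy}
\label{app:A}

In $3+1$ form, $8\pi$ times the Lagrangian of the metric and the scalar field is
\[
\int N\left[\tfrac12(K_{ij}K^{ij}-K^2)+\Pi^2+\tfrac12R[\gamma]-|D\varphi|^2-2V\right]d\Sigma .
\]
The fluid enters the field equations through the variation of its Lagrangian with respect to the fields. Up to terms quadratic in $w$, $8\pi$ times this variation is
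\begin{equation}
8\pi\int\left[-N\rho\,(\delta\Phi+\alpha\,\delta\varphi)+Np\left(\tfrac12\gamma^{ij}\delta\gamma_{ij}+3\alpha\,\delta\varphi\right)+(\rho+p)w_i\,\delta S^i\right]d\Sigma .
\label{src}
\end{equation}
We split $\rho$ and $p$ into the hydrostatic functions $\rho(\Phi,\varphi)$ and $p(\Phi,\varphi)$, evaluated on the perturbed fields, and first-order remainders. By (\ref{H}) the remainders are $(\rho+p)G/c_e^2$ and $(\rho+p)(G-\kappa\Theta)$. There is no surface layer, because $\rho$ and $p$ vanish at $r=R$. By (\ref{thermo}), the hydrostatic part of (\ref{src}) is the variation of $8\pi\int Np(\Phi,\varphi)\,d\Sigma$, which combines with the field terms to give $-I$.

The linearized field equations are therefore the Euler--Lagrange equations of
\begin{equation}
L=\cK_g-Q+8\pi\int\sigma\left[(G-\kappa\Theta)\tau-\frac G{c_e^2}(\nu+\alpha\chi)+\frac{w_iS^i}N\right]d\Sigma ,
\label{L}
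\end{equation}
where $\cK_g$ is (\ref{K}) without its fluid term. The fields $h_{ij},\nu,S^i,\chi$ are varied before the gauge is fixed, with the sources $G,\Theta,w_i$ held constant. Varying $S^i$ gives (\ref{momc}), and varying $\nu$ gives the Hamiltonian constraint.

Put $q=(h_{ij},\chi)$ and $\mathcal LS=(2D_{(i}S_{j)},S^iD_i\varphi)$. Then $\cK_g$ is a quadratic form in $\partial_tq-\mathcal LS$ with static coefficients. If $P$ denotes the momentum conjugate to $q$, it follows that $d\cK_g/dt=\langle\partial_tP,\partial_tq-\mathcal LS\rangle$. The time derivative of (\ref{momc}) gives
\[
\langle\partial_tP,\mathcal LS\rangle=8\pi\int\frac\sigma N\,S^i\partial_tw_i\,d\Sigma .
\]
Contracting the equations for $q$ and $\nu$ with $\partial_tq$ and $\partial_t\nu$, we find
\begin{equation}
\frac d{dt}(\cK_g+Q)=8\pi\int\sigma\left[(G-\kappa\Theta)\partial_t\tau-\frac G{c_e^2}\partial_t(\nu+\alpha\chi)-\frac{S^i\partial_tw_i}N\right]d\Sigma .
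\label{e1}
\end{equation}
Next we contract (\ref{euler}) with $8\pi\sigma\partial_t\zeta^i$, integrate by parts, and use (\ref{Theta}) and (\ref{cont}). This gives
\begin{equation}
\frac d{dt}\,4\pi\int\sigma|w|^2d\Sigma=8\pi\int\sigma\left[\frac{S^i\partial_tw_i}N-G\Big(\frac{\partial_tH}{c_e^2}+\partial_t\tau\Big)-\kappa\Theta\,(\partial_t\Theta-\partial_t\tau)\right]d\Sigma .
\label{e2}
\end{equation}
The boundary terms at infinity vanish by the fall-off conditions. Those at $r=R$ vanish because the fields are $C^1$, and because $\sigma\to0$ while $G$, $\Theta$ and $\partial_t\zeta^i$ stay bounded. The right-hand sides of (\ref{e1}) and (\ref{e2}) add up to
\[
-8\pi\int\sigma\left(\frac{G\,\partial_tG}{c_e^2}+\kappa\Theta\,\partial_t\Theta\right)d\Sigma ,
\]
so $d\cE/dt=0$.

\section{The second variation of the static action}
\label{app:B}

Consider the metric $\hat\gamma=e^{2a}dx^2+s^2e^{2b}d\Omega^2$, where $a$ and $b$ may depend on the angles, and let $\Delta_\Omega$ be the Laplacian of the unit sphere. The Gauss equation for the surfaces of constant $x$ gives, up to a divergence,
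\[
\tfrac12R[\hat\gamma]\,d\hat\Sigma=\left\{e^a(1-\Delta_\Omega b)+e^{-a}\left[(se^b)'\right]^2\right\}dx\,d\Omega .
\]
Since the background is a stationary point of $I$, we may compute $Q$ in this parametrization. We take $a$, $b$ and $u=\delta\psi$ proportional to $Y_{lm}$ and integrate over the angles. By (\ref{Ihat}), the integrand of $Q$ is the quadratic part of
\begin{equation}
-e^a+\lambda(|u|^2-ab)+s^2e^{2b-a}\left[|v+u'|^2-(k+b')^2\right]+s^2e^{2b+a}W(\psi+u).
\end{equation}
The linear part gives the first two equations in (\ref{bg}) together with $s''/s=-|v|^2-W$, and these imply the third. The quadratic part is
\begin{align}
&-\tfrac12a^2+\lambda(|u|^2-ab)+s^2\Big[|u'|^2-b'^2+2(2b-a)(v\cdot u'-kb')+\tfrac12(2b-a)^2(|v|^2-k^2)\nonumber\\
&\hspace{4cm}+\tfrac12u\cdot W_{\psi\psi}u+(2b+a)\nabla W\cdot u+\tfrac12(2b+a)^2W\Big].
\end{align}
We eliminate $W$ and $\nabla W$ by (\ref{bg}) and use $(s^2k)'=2s^2(k^2-|v|^2)-1$. The expression becomes
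\begin{align}
&s^2\left(|u'|^2+\tfrac12u\cdot W_{\psi\psi}u\right)+\lambda|u|^2-(\lambda-2)ab-s^2\left(b'^2+4b'\,v\cdot u\right)+s^2a^2(|v|^2-k^2)\nonumber\\
&\qquad+2s^2a\left[k(b'+2v\cdot u)-v\cdot u'+v'\cdot u\right]+\left(4s^2b\,v\cdot u-2s^2kb^2\right)' .
\end{align}
The total derivative integrates to zero by Appendix \ref{app:C}. The identity
\[
-b'^2-4b'\,v\cdot u+2ka(b'+2v\cdot u)-k^2a^2=4(v\cdot u)^2-J^2
\]
then gives (\ref{Q}).

For $l=0$, a change of radial coordinate by $\xi$, with $\xi/x\in\cH$, adds $(\xi',k\xi,\xi v,\xi\eta')$ to $(a,b,u,H)$. It leaves $G$ and $u-zv$ fixed and replaces $J$ by $J-\xi/s^2$. The integrand of (\ref{Q2}) changes by $(2\xi b+k\xi^2)'$, so $\cU$ is invariant. The choice $\xi=-r\hat K/(2r')$ sets $\hat K$ to zero.

\section{Elementary estimates}
\label{app:C}

The functions $s/x$, $r/x$, $N$ and $xk$ are bounded above and below by positive constants. The vectors $v$ and $v'$ are bounded, and at infinity they are $O(x^{-2})$ and $O(x^{-3})$. In particular $v\in\cH_2$.

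\emph{Boundary terms and density.} For $f\in\cH$ the derivative $(xf^2)'=f^2+2xff'$ is integrable. Hence $xf^2$ has limits at $0$ and $\infty$, and they vanish because $f^2$ is integrable. The same identity bounds $\sup xf^2$ by a multiple of the squared norm of $f$. Cutoff functions of the form $\theta(x/x_0)$ have $s\,|d\theta/dx|$ bounded uniformly in $x_0$. Cutting off at both ends and mollifying proves the density statement of Section \ref{sec:III}.

\emph{Continuity of $Q$.} Equations (\ref{bg}) and the fall-off conditions imply that $s^2V$ and $s^2V_{,\varphi}$ are bounded. The matrix $s^2M$ is thus bounded, apart from two contributions. One is the $V_{,\varphi\varphi}$ term, which is included in the norm of $\cH_2$. The other is proportional to $(\rho+p)/c_e^2$ and is integrable near the surface, where functions in $\cH$ are uniformly bounded by their norm. The remaining terms of (\ref{Q}) are controlled because $s|v|$, $s^2|v'|$ and $sk$ are bounded.

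\emph{The function $zv$.} If $a\in L^2$, Hardy's inequality gives $z/x\in L^2$. The quantities $x|v|$, $xs|v|$, $xs|v'|$ and $V_{,\varphi\varphi}$ are bounded, so $zv\in\cH_2$.

\emph{The lapse (\ref{f}).} The function $j=s|J|$ lies in $L^2$, and
\[
|f(x)|\le Cx\int_x^\infty\frac{j(y)}{y^2}\,dy=C\int_1^\infty\frac{j(xy)}{y^2}\,dy .
\]
Minkowski's inequality gives $\|f\|_{L^2}\le C\|j\|_{L^2}\int_1^\infty y^{-5/2}dy<\infty$. Then $sf'=s(k-2\Phi')f-sJ$ also lies in $L^2$, and so $f\in\cH$.

\end{document}
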